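\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\len{\mathrm{len}}
\def\QD{\mathrm{QD}}
\def\QS{\mathrm{QS}}
\def\LF{\mathrm{LF}}
\def\SLE{\mathrm{SLE}}
\def\E{\mathbb E}
\def\DD{\mathbb D}
\def\HH{\mathbb H}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\ep{\varepsilon}
\def\ka{\mathsf a}
\def\wt{\widetilde}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Brownian loops on Liouville surfaces\\ and an exact formula for the Laplacian determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
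Let $\lambda_1\le\lambda_2\le\cdots$ be the nonzero Laplace eigenvalues of the unit-area Liouville quantum gravity sphere with $\gamma=\sqrt2$, and let $D(s)$ be the renormalized product $\prod_j(1+s/\lambda_j)$. We prove that
$$\E D(2\pi\sigma)=\frac{e^{\ka\sigma}}{\Gamma(1+\sigma)}$$
for a constant $\ka$. Thus the expected characteristic polynomial vanishes exactly at the energies $2\pi,4\pi,6\pi,\dots$. For the disk of boundary length $L$, the factor $1/\Gamma(1+\sigma)$ becomes Tricomi's function $U(\sigma,1,L^2/4)$.

For $s>0$, $D(s)$ is the partition function of a Brownian loop soup of central charge $2$, truncated at Liouville length about $1/s$. We deduce that weighting by it and sending $s\to\infty$ turns the law of area and boundary length at central charge $-2$ into the law at central charge $0$. The surface is never smoothed.
\end{abstract}

\section{Introduction}

We begin with the dictionary between spectra and loops. Let $m$ be an area measure on a planar domain, for instance $m=e^\rho dz$, and let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $-\Delta u=\lambda um$. The \emph{length} $\len(\omega)$ of a Brownian path $\omega$ is its duration when time is measured by $m$. Under the Brownian loop measure $\mu$ of \cite{LW}, the length has law $t^{-1}\sum_je^{-t\lambda_j}dt$. Formally, then,
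\begin{equation}\label{formal}
\exp\int(1-e^{-s\,\len})\,d\mu=\prod_j(1+s/\lambda_j).
\end{equation}
The integral counts the loops longer than about $1/s$. Its remaining divergence is logarithmic and proportional to the area.

Liouville quantum gravity (LQG) with parameter $\gamma$ has matter central charge $\mathbf c=25-6Q^2$, where $Q=2/\gamma+\gamma/2$. According to Polyakov, David, and Distler and Kawai \cite{Pol,Dav,DK}, weighting such a surface by $(\det\Delta)^{-\mathbf c'/2}$ should produce LQG of central charge $\mathbf c+\mathbf c'$. This weight is the exponential of $\mathbf c'/2$ times the loop mass. Ang, Park, Pfeffer and Sheffield \cite{APPS} proved a version of the statement for regularized fields. Park, Pfeffer and Sheffield \cite{PPS} strengthened it by extending the Polyakov--Alvarez expansion of the loop mass, uniformly, to families of Lipschitz $\rho$. In both works the field is smoothed before the loop cutoff is removed, so that the loop mass sees a finite Dirichlet energy. An actual LQG surface has infinite energy, and that expansion does not apply to it.

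Here we compute the expectation of \eqref{formal} on the actual surface, for every cutoff $s$, when $\gamma=\sqrt2$. This is the case $\mathbf c=-2$, $\mathbf c'=2$.

The operator in question generates Liouville Brownian motion \cite{GRV,Ber}. Berestycki and Wong proved Weyl's law for it \cite{BW}. See \cite{Survey,BK,Cai} for a survey, heat trace asymptotics and simplicity of the spectrum. We know of no earlier exact formula for this spectrum at finite energy. The recent preprint \cite{DW} also concerns determinant weighting of a quantum disk. We have not had access to its text, so we neither use it nor compare with it.

The closest earlier computation is in physics. Gorsky, Kazakov, Levkovich-Maslyuk and Mishnyakov \cite{GKLM} solved a matrix model for the massive Laplacian determinant on random planar graphs. They found a flow from $\mathbf c=-2$ to $\mathbf c=0$ governed by the Lambert function, and computed disk partition functions. Our formula \eqref{solution} should be regarded as the continuum form of their prediction. Similar formulas appear in Kostov's work on the $O(n)$ model \cite{Kos}, and \cite{BC} gives a rigorous enumeration of maps with unrooted forests. Our proof uses no discrete model. It derives a loop equation, in the spirit of Tutte's, from the conformal welding of quantum disks.

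\subsection{Main result}

From now on $\gamma=\sqrt2$ unless stated otherwise, and Brownian motion has generator $\Delta$.

\begin{defn}
Let $\QD$ and $\QS$ be the infinite measures on unmarked quantum disks and quantum spheres \cite{DMS,AHS2}. A sample has area measure $m$ and area $A$. A disk also has boundary length measure $\nu$ and boundary length $L$. Let $\mathbf P$ be $\QD$ conditioned on $A=1$, with expectation $\mathbf E$.
\end{defn}

For general $\gamma$, the laws of $(A,L)$ under $\QD$ and of $A$ under $\QS$ are constant multiples of
\begin{equation}\label{laws}
L^{4/\gamma^2-2}A^{-1-4/\gamma^2}\exp\Bigl(-\frac{L^2}{4A\sin(\pi\gamma^2/4)}\Bigr)dA\,dL\qquad\text{and}\qquad A^{-2-4/\gamma^2}dA;
\end{equation}
see \cite{DMS,AG,ARS}. For $\gamma=\sqrt2$ we normalize them to be $\frac1{16}A^{-3}e^{-L^2/4A}dA\,dL$ and $A^{-4}dA$.

\begin{defn}
Let $\lambda_j$ be the Dirichlet eigenvalues of a disk, or the nonzero eigenvalues of a sphere. Put
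\[
T_\lambda=\sum_j\Bigl(\frac1{\lambda_j}-\frac1{\lambda_j+\lambda}\Bigr)-\frac A{2\pi}\log\lambda,\qquad T=\lim_{\lambda\to\infty}T_\lambda,\qquad
D(s)=e^{sT}\prod_j\Bigl(1+\frac s{\lambda_j}\Bigr)e^{-s/\lambda_j}.
\]
\end{defn}

The entire function $D$ depends only on the spectrum. On a disk and for $s\ge0$, Frullani's integral gives the rigorous form of \eqref{formal}:
\begin{equation}\label{loopform}
D(s)=\lim_{\lambda\to\infty}\lambda^{-sA/2\pi}\exp\int(1-e^{-s\,\len})(1-e^{-\lambda\,\len})\,d\mu .
\end{equation}
If $m$ has unit mass, the definition also gives
\begin{equation}\label{scaling}
D(2\pi\sigma;Am)=A^{\sigma A}D(2\pi\sigma A;m).
\end{equation}
Tricomi's function $U(\sigma,1,\xi)$ is entire in $\sigma$. For $\sigma,\xi>0$ it is given by
\begin{equation}\label{tricomi}
U(\sigma,1,\xi)=\frac1{\Gamma(\sigma)}\int_0^\infty e^{-\xi v}v^{\sigma-1}(1+v)^{-\sigma}dv .
\end{equation}

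\begin{theorem}\label{thm-disk}
Under $\mathbf P$ the limit $T$ exists almost surely, and $\sup_{|s|\le s_0}|D(s)|$ has moments of all orders for every $s_0$. There is a real constant $\ka$ such that, almost surely, for all $\sigma\in\mathbb C$,
\[
\mathbf E\bigl[D(2\pi\sigma)\mid L\bigr]=e^{\ka\sigma}\,U(\sigma,1,L^2/4).
\]
\end{theorem}

\begin{theorem}\label{thm-sphere}
On the unit-area quantum sphere the limit $T$ exists almost surely. With the same constant $\ka$, for all $\sigma\in\mathbb C$,
\[
\E D(2\pi\sigma)=\frac{e^{\ka\sigma}}{\Gamma(1+\sigma)} .
\]
\end{theorem}

\begin{remark}[Sum rules]
We do not evaluate $\ka$, which only fixes the mean of $T$. Each higher Taylor coefficient gives an identity free of unknown constants. On the sphere the first of these is $\E\sum_j\lambda_j^{-2}=\frac1{24}+\operatorname{Var}T$.
\end{remark}

The change of central charge follows by sending the cutoff to zero.

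\begin{theorem}\label{thm-charge}
Let $\mathsf b_\sigma=\sigma(\ka+1-\log\sigma)$. As $\sigma\to\infty$, the densities of $(A,L)$ and of $A$ under
\[
\sigma^{-1/4}e^{-\mathsf b_\sigma A+\sqrt\sigma L}\,D(2\pi\sigma)\,d\QD\qquad\text{and}\qquad \sqrt{2\pi\sigma}\,e^{-\mathsf b_\sigma A}\,A\,D(2\pi\sigma)\,d\QS
\]
converge locally uniformly to $\frac1{16}L^{-1/2}A^{-5/2}e^{-L^2/8A}$ and to $A^{-7/2}$, respectively. Up to constant factors and the unit of boundary length, these are the laws \eqref{laws} for $\gamma=\sqrt{8/3}$.
\end{theorem}

\begin{remark}[Counterterms and scope]
The exponential factors remove an area term and a perimeter term, as one must also do on a smooth surface. The factor $A$ on the sphere is the usual zero-mode factor in $(\det'\Delta/A)^{-\mathbf c'/2}$. The theorem identifies the partition function at every area and boundary length. We do not prove that the weighted field itself converges; see Question~\ref{q-field}.
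\end{remark}

\subsection{Proof outline}

We first state the results that we import. Define $\QD_1(a)$ by disintegrating over boundary length: $L\cdot\QD=\int_0^\infty\QD_1(a)\,da$. Let $H(x,y)\,dx\,dy$ be the conformally invariant measure on endpoints of Brownian excursions. In $\HH$ we have $H=1/(\pi(x-y)^2)$. Given their endpoints, all curves are sampled independently of the surface.

\begin{prop}\label{weld}
The following hold up to positive constant factors.
\begin{enumerate}
\item[(i)] The measure $A\cdot\QD$, with a point marked according to $m/A$, is described by the Liouville field $\LF$ with one bulk insertion $\gamma$.
\item[(ii)] Sample a disk from $\QD$ and $(x,y)$ from $H$. Let $\ell_1,\ell_2$ be the lengths of the two boundary arcs, and cut along a chordal $\SLE_2$ from $x$ to $y$. The two pieces and $(\ell_1,\ell_2)$ have law $\int_0^\infty\QD_1(\ell_1+t)\times\QD_1(\ell_2+t)\,dt\;d\ell_1d\ell_2$.
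\item[(iii)] Sample a disk from $\QD$, a point $z$ from $m$, and $x$ from harmonic measure seen from $z$. Cut along a radial $\SLE_2$ from $x$ to $z$. The slit disk and the original length $L$ have law $\int_0^\infty\QD_1(L+2t)\,dt\;dL$.
\item[(iv)] Sample a sphere from $\QS$ and two points from $m$, and cut along a whole-plane $\SLE_2$ joining them. The resulting disk has law $L\cdot\QD$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is in \cite[Section 3]{ARS}. The two-pointed disk of weight $4$ has boundary insertions $\gamma-2/\gamma=0$. By \cite[Theorem 1.2 and Section 2]{AHS2}, it and $\QD\otimes H$ both give the Liouville field with no insertions when they are embedded in $(\HH,0,\infty)$ with a Haar-distributed dilation. So they are proportional, and (ii) is \cite[Theorem 2.2]{AHS1} with weights $2,2$. Part (iii) is \cite[Theorem 1.1]{AY} with weights $2,2,2$, for which the bulk insertion is $Q-1/\gamma=\gamma$ and the boundary insertion is $0$. Part (iv) is \cite[Theorem 2.4]{AHS1} with one disk of weight $2=4-\gamma^2$.
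\end{proof}

We also use standard moment bounds for multiplicative chaos \cite{RV} and standard identities for loop measures \cite{LeJan,FR}. Call a measure \emph{$R$-regular}, where $R\ge2$, if every ball of radius $t$ has mass at most $Rt^{1/10}$. The proof rests on four lemmas, proved in Sections~\ref{sec-area}--\ref{sec-arcs}. The first constructs $D$.

\begin{lem}\label{lem-exist}
Embed a sample from $\mathbf P$ in $\DD$ with an $m$-typical point at $0$. There are $\delta>0$ and a random $R$ with $\mathbf ER^\delta<\infty$ such that $m$ is $R$-regular and $|T_\lambda-T|\le\lambda^{-\delta}$ for $\lambda\ge R$. Moreover $|T|\le C\log R$, and $|\log D(s)|\le Cs\log((2+s)R)$ for $s\ge0$.
\end{lem}

For a curve $\eta$ of zero area in $\Omega$, let $\Lambda_s(\eta)=\int_{\omega\cap\eta\ne\emptyset}(1-e^{-s\,\len})d\mu$. By \eqref{loopform},
\begin{equation}\label{cut}
D_{\Omega\setminus\eta}(s)=e^{-\Lambda_s(\eta)}D_\Omega(s),
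\end{equation}
and $D$ is multiplicative over components. The second lemma averages this identity over $\eta$.

\begin{lem}\label{lem-sle}
Let $m$ be a regular measure on $\DD$. Let $\eta$ be an $\SLE_2$ from $x\in\partial\DD$ to a boundary or interior point. Let $\tau$ be the length of a Brownian path started at that point and conditioned to exit at $x$. Then $\E e^{-\Lambda_s(\eta)}=\E e^{-s\tau}$ for $s\ge0$. The identity also holds for each Taylor coefficient at $s=0$, taken inside the expectations.
\end{lem}

\begin{lem}\label{lem-mom}
For all $q,s_0>0$ we have $\mathbf E\sup_{|s|\le s_0}|D(s)|^q<\infty$.
\end{lem}

By Lemma~\ref{lem-mom} it suffices to work with the coefficients of $D(2\pi\sigma)=\sum_ne_n\sigma^n$. Let $\ell=\min(\ell_1,\ell_2)$, and let $D_1,D_2$ be the determinants of the two sides of a chord. By \eqref{cut} and Lemma~\ref{lem-sle},
\begin{equation}\label{key}
D\iint H\ell^p=\iint H\ell^p\,\E[D_1D_2]+D\iint H\ell^p\,(1-\E e^{-s\tau}).
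\end{equation}
We integrate over the surface and let $p\to0$. On the right, the first term is then quadratic in the unknown expectation of $D$, and the second is linear. The left side diverges at $p=0$. The last lemma shows that its finite part is a local term.

\begin{lem}\label{lem-arcs}
Fix $\beta>0$, $n\ge0$ and $g\in C_c^\infty(0,\infty)$. The integral
\[
\cI(p)=\QD\Bigl[e^{-\beta A}e_n\,g(L)\iint H(x,y)\,\ell^p\,dx\,dy\Bigr]
\]
converges absolutely for $1<\Re p<3/2$ and extends meromorphically to $0<\Re p<3/2$. There is a function $\chi$, independent of $\beta,n,g$, such that
\[
\cI(p)=\chi(p)\Bigl(\QD\bigl[e^{-\beta A}e_n\,Lg'(L)\bigr]+o(1)\Bigr)+o(1)\qquad\text{as }p\downarrow0 .
\]
\end{lem}

Section~\ref{sec-solve} solves the resulting equation. Section~\ref{sec-sphere} treats the sphere and the limit $\sigma\to\infty$.

\section{Short loops vs.\ area}\label{sec-area}

We prove Lemma~\ref{lem-exist} by making the zooming-in argument of \cite{BW} quantitative. Let $G$ be the Dirichlet Green's function of $-\Delta$ on $\Omega$. As an operator on $L^2(m)$ it has eigenvalues $1/\lambda_j$. Let $\mu_z$ be the measure on Brownian paths in $\Omega$ from $z$ to $z$, so that
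\begin{equation}\label{root}
\int\len\cdot F\,d\mu=\int m(dz)\int F\,d\mu_z
\end{equation}
for functions $F\ge0$ of the unrooted loop.

\begin{prop}\label{det}
Let $m$ be $R$-regular on $\Omega\subset\DD$, let $z\in\Omega$, and let $\lambda\ge2$.
\begin{enumerate}
\item[(a)] $\int G(z,w)^k\,m(dw)\le C_k(1+A)\log^kR$.
\item[(b)] $\int\min(1,\lambda\,\len)\,d\mu_z\le C\log(\lambda R)$.
\item[(c)] Suppose $r\le1/8$, $B(z,r)\subset\Omega$, and every ball of radius $r^2$ centered in $B(z,r/2)$ has mass at least $1/\lambda$. Then
\[
\int_{\omega\not\subset B(z,r)}e^{-\lambda\,\len/2}\,d\mu_z\le C\log(1/r)\exp\Bigl(-\frac1{Cr\log(\lambda R)}\Bigr).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For (a), split the integral at $|w-z|=R^{-10}$. For (b), let $t=(\lambda R)^{-10}$. The paths leaving $B(z,t)$ have mass at most $C\log(1/t)$. The others contribute at most $\lambda\int G_{B(z,t)}(z,w)^2m(dw)\le C$.

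For (c), run Brownian motion from a point $w\in B(z,r/2)$ until it has moved a distance $2r^2$. Choose a probability measure $m'\le\lambda m$ on $B(w,r^2)$, and let $V$ be the $m'$-length of the path. Then $\E V\ge c$. Kac's moment formula and (a) give $\E V^2\le C\log(\lambda R)\E V$. By Paley--Zygmund, $\E e^{-V/2}\le1-c/\log(\lambda R)$. A path from $z$ makes at least $c/r$ such steps before leaving $B(z,r)$. The paths from the exit point back to $z$ have mass at most $C\log(1/r)$.
\end{proof}

Let $m^\circ$ be the area measure of $h+\gamma\log|z|^{-1}$, where $h$ is a free-boundary Gaussian free field (GFF) on $\DD$ with mean zero on $\partial\DD$. Let $A^\circ$ be its mass. Adding to this field a constant with law $e^{(\gamma-Q)c}dc$ gives $\LF$. Hence $\mathbf P$ is the law of $m^\circ/A^\circ$ weighted by $(A^\circ)^{1/2}$. Let $N_\ep$ be the $\ep$-neighborhood of $\{0\}\cup\partial\DD$.

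\begin{prop}\label{reg}
The measure $m^\circ$ is $R$-regular with $\E R^{3/4}<\infty$, and $\E\,m^\circ(N_\ep)^{3/4}\le C\ep^{1/8}$.
\end{prop}

\begin{proof}
Let $S$ be a Whitney square of $\DD\setminus\{0\}$ of side $t$. By the Markov property in a neighborhood of $S$, the measure $m^\circ|_S$ is at most $Y_S$ times a rescaled copy of an independent zero-boundary chaos. Here $Y_S=t^3\exp(\gamma\sup_S\mathfrak h)$, where $\mathfrak h$ is the harmonic part of the field.

For the zero-boundary chaos, the mass of a square of side $t'$ has $\frac32$-moment $O(t'^{9/4})$. Summing over dyadic squares shows that its regularity constant is integrable. There are $O(1/t)$ squares $S$ near $\partial\DD$, each with $\E Y_S^{3/4}\le Ct^{9/8}$. There are $O(1)$ near $0$, each with $\E Y_S^{3/4}\le Ct^{3/16}$. Subadditivity of $y\mapsto y^{3/4}$ gives the second claim, and also $\E R^{3/4}\le C\sum_{t\text{ dyadic}}t^{1/8-3/40}$.
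\end{proof}

\begin{prop}\label{weyl}
For some $\delta>0$, the eigenvalues of $m^\circ$ satisfy
\[
\mathbb P\Bigl[\Bigl|\lambda\sum_j(\lambda_j+\lambda)^{-2}-\frac{A^\circ}{2\pi}\Bigr|>\lambda^{-\delta}\text{ for some }\lambda\ge\lambda_*\Bigr]\le C\lambda_*^{-\delta}.
\]
\end{prop}

\begin{proof}
Call a quantity \emph{small} if it is $O(\lambda^{-\delta})$ for some $\delta>0$. Call an event \emph{likely} if its complement has small probability. Put
\[
\psi_\Omega(z;\lambda m)=\int\lambda\,\len\,e^{-\lambda\,\len}d\mu_z .
\]
By \eqref{root}, $\lambda\sum_j(\lambda_j+\lambda)^{-2}=\int\psi_\DD\,dm^\circ$.

Let $r=\lambda^{-\theta}$ for a sufficiently small $\theta>0$. Chaos has negative moments, so for each measure below it is likely that the mass hypothesis of Proposition~\ref{det}(c) holds at all points considered. It is also likely that $R\le\lambda$. Then $\psi\le C_0\log\lambda$, and replacing $\Omega$ by $B(z,r)$ changes $\psi$ by less than any power of $\lambda$. By Proposition~\ref{det}(b), multiplying the measure by $e^f$ with $\|f\|_\infty\le1$ changes $\psi$ by at most $C\|f\|_\infty\log\lambda$.

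\smallskip\noindent\emph{Step 1: The mean at a typical point.}
Let $m^*$ be the chaos in $\DD$ of a whole-plane GFF with mean zero on $\partial\DD$, plus $\gamma\log|z|^{-1}$. It satisfies the same regularity bound as $m^\circ$. Let $\bar\psi(\lambda)=\E\psi_\DD(0;\lambda m^*)$.

For $t\in[1,2]$, let $\varrho\le1$ be the largest radius at which the circle average of this field, plus $Q\log\varrho$, equals $-\gamma^{-1}\log t$. By the strong Markov property, $tm^*$ on $\varrho\DD$ is a rescaled copy of $m^*$. It is likely that $\varrho\ge r$. So $|\bar\psi(t\lambda)-\bar\psi(\lambda)|$ is small; on the unlikely event we use Proposition~\ref{det}(b) and Cauchy--Schwarz. Therefore $\bar\psi(\lambda)-c_0$ is small for some constant $c_0$.

\smallskip\noindent\emph{Step 2: Averaging.}
Let $f(z)=\min(\psi_{B(z,r)}(z;\lambda m^\circ),C_0\log\lambda)-c_0$. Let $\ep=r^{\theta'}$ with $\theta'>0$ sufficiently small. Take a grid of mesh $r^{1/4}$. For each grid square $S\subset\DD\setminus N_\ep$, let $S'$ be the set of its points at distance at least $r^{1/2}$ from $\partial S$. The mass outside $\bigcup S'$ is likely to be small, by Proposition~\ref{reg} and a first moment bound $\ep^{-C}r^{1/4}$. It remains to bound $\sum_SZ_S$, where $Z_S=\int_{S'}f\,dm^\circ$.

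The $Z_S$ are independent given the $\sigma$-field $\cF$ generated by the field outside the open squares. The von Bahr--Esseen inequality gives
\[
\E\Bigl|\sum_S(Z_S-\E[Z_S\mid\cF])\Bigr|^{3/2}\le C(\log\lambda)^{3/2}\sum_S\E\,m^\circ(S)^{3/2}\le C(\log\lambda)^{3/2}\ep^{-C}r^{1/16}.
\]
Let $\E_z$ refer to the field shifted by $\gamma\operatorname{Cov}(h(\cdot),h(z))$, and let $\cF_z\supset\cF$ be generated by the field outside $B(z,r^{1/2})$. Girsanov's theorem gives
\[
\E\Bigl|\sum_S\E[Z_S\mid\cF]\Bigr|\le\ep^{-C}\sup_z\E_z\bigl|\E_z[f(z)\mid\cF_z]\bigr| .
\]
In $B(z,r^{1/2})$ the shifted field is the sum of a zero-boundary GFF, $\gamma\log|\cdot-z|^{-1}$, and a harmonic function. Adding an independent harmonic function that vanishes at $z$ turns the non-radial part of that GFF into the non-radial part of a whole-plane GFF. The oscillations of both harmonic functions on $B(z,r)$ are $r^{1/2}$ times variables with Gaussian tails.

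Thus $\lambda m^\circ$ on $B(z,r)$, rescaled, equals $\lambda'm^*$ up to a density whose logarithm is likely to be small. Here $\lambda'$ is $\lambda r^3$ times the exponential of $\gamma$ times the circle average on $\partial B(z,r)$, and $m^*$ is independent of $(\lambda',\cF_z)$. It is likely that $\lambda^{1/2}\le\lambda'\le\lambda^2$. Step 1 now shows that the supremum is small, with an exponent independent of $\theta'$.

\smallskip\noindent\emph{Step 3: All $\lambda$, and the constant.}
We have shown that $\lambda\sum_j(\lambda_j+\lambda)^{-2}-c_0A^\circ$ is likely to be small, say with exponent $\delta$. The function $\lambda^2\sum_j(\lambda_j+\lambda)^{-2}$ is increasing. A union bound over $\lambda^{\delta/2}$ evenly spaced points in each dyadic interval $[\lambda,2\lambda]$ gives the proposition, with a smaller $\delta$ and with $c_0$ in place of $1/2\pi$.

The same argument applies to the zero-boundary GFF, with the same $c_0$. By Karamata's theorem, $c_0$ is then the constant in Weyl's law. By \cite{BW} that constant is $1/(4\pi-\pi\gamma^2)=1/2\pi$ for the generator $\Delta$.
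\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-exist}]
The quantity in Proposition~\ref{weyl} is $\lambda\,\partial_\lambda T_\lambda$. The variables $A^\circ$ and $1/A^\circ$ have polynomial tails, and the weight $(A^\circ)^{1/2}$ lies in $L^{3/2}$. So the polynomial bounds of Propositions~\ref{reg} and~\ref{weyl} pass to $\mathbf P$. This proves the first assertion.

By \eqref{root} and Proposition~\ref{det}(b), for all $\lambda\ge0$,
\[
0\le\sum_j\Bigl(\frac1{\lambda_j}-\frac1{\lambda_j+\lambda}\Bigr)\le C\log((2+\lambda)R).
\]
Taking $\lambda=R$ bounds $T$. The derivative $\partial_s\log D$ equals $T$ minus this sum at $\lambda=s$, which bounds $\log D$.
\end{proof}

\section{Determinant ratios vs.\ Brownian lengths}\label{sec-sle}

Lemma~\ref{lem-sle} is the continuum form of the fact that a random walk consists of its loop erasure and the loops that meet it. This principle goes back to \cite{LW} and underlies massive $\SLE_2$ \cite{MS,CW}. We need it for singular $m$, so we give a proof, based on the Poisson kernel martingale of \cite{LSW}.

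Let $G_t$ be the Green's function of the complement of $\eta[0,t]$, and let $g_t$ be the Loewner map. On the diagonal put $G_t(a,a)=\lim_{b\to a}(G_t-G_0)(a,b)\le0$. We define functions $p_t$ and $q_t$ as follows.
\begin{itemize}
\item In the radial case with target $z$, let $p_t$ be the Poisson kernel at the tip, normalized by $p_t(z)=1$. Let $q_t=G_t(z,\cdot)$.
\item In the chordal case, work in $(\HH,0,\infty)$ with driving function $\mathsf w_t$. Let $p_t=\Im\frac{-1}{g_t-\mathsf w_t}$ and $q_t=\frac1\pi\Im g_t$.
\end{itemize}
In both cases $p_t(a)$ is a local martingale. Loewner's equation gives, for a constant $c>0$,
\begin{equation}\label{hadamard}
\partial_tG_t(a,b)=-c\,p_t(a)p_t(b),\qquad\partial_tq_t(b)=-c\,p_t(b).
\end{equation}

\begin{prop}\label{bordered}
For distinct interior points $z_1,\dots,z_n$ other than the target,
\[
\E\det[G_\infty(z_i,z_j)]=\det[G_0(z_i,z_j)-p_0(z_i)q_0(z_j)].
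\]
Moreover $\E|G_\infty(a,a)|^k\le k!B^k$, where $B=1/\pi$ in the chordal case and $B=C(1+G_0(z,a))$ in the radial case.
\end{prop}

\begin{proof}
Let $M_t=\det[G_t(z_i,z_j)-p_t(z_i)q_t(z_j)]$. This is the determinant of the bordered matrix $\left(\begin{smallmatrix}G_t&p_t\\q_t^{\mathsf T}&1\end{smallmatrix}\right)$. Its last column is a local martingale. By \eqref{hadamard}, the derivative of every other column is a multiple of the last. So $M_t$ is a local martingale.

Expanding along the cycle through the border gives
\begin{equation}\label{cycle}
M_t=\sum_{k=0}^n(-1)^k\sum_{i_1,\dots,i_k\text{ distinct}}q_t(z_{i_1})G_t(z_{i_1},z_{i_2})\cdots G_t(z_{i_{k-1}},z_{i_k})p_t(z_{i_k})\,\det[G_t]_{\mathrm{rest}}.
\end{equation}
The last determinant is over the unused indices, and the term $k=0$ is $\det[G_t]$.

In terms of the hyperbolic distance $d$, we have $G_t=\frac1{2\pi}\log\coth(d/2)$, and Harnack's inequality gives $p_t(b)/p_t(a)\le e^d$. Hence, for $a\ne b$,
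\begin{equation}\label{threeG}
G_t(a,b)\,p_t(b)/p_t(a)\le C(1+G_0(a,b)),\qquad q_t(a)p_t(a)\le B.
\end{equation}
For $n=1$, this shows that the increasing process $-G_t(a,a)$ has conditional expected future increase at most $B$. That implies the moment bound. By \eqref{cycle} and \eqref{threeG}, $\sup_t|M_t|$ is then integrable for every $n$.

Finally, $q_t(a)p_t(a)\to0$ as $t\to\infty$. In the chordal case this product is $\frac1\pi\sin^2\arg(g_t(a)-\mathsf w_t)$. In the radial case $q_t(a)\to0$, while the positive local martingale $p_t(a)$ has a finite limit. So only the term $k=0$ survives.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-sle}]
Integrate Proposition~\ref{bordered} against $m^{\otimes n}/n!$. Fubini's theorem applies by Proposition~\ref{det}(a). The Hilbert--Carleman formula says that determinants with zero diagonal are the coefficients of $\det_2(1+sG)=\prod_j(1+s/\lambda_j)e^{-s/\lambda_j}$. So the left side becomes the expected coefficient of $s^n$ in
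\[
\det\nolimits_2(1+sG_\infty)\exp\Bigl(s\int G_\infty(a,a)\,m(da)\Bigr)=\det\nolimits_2(1+sG_0)\,e^{-\Lambda_s(\eta)} .
\]
By \eqref{cycle} and Kac's moment formula, the right side becomes the coefficient of $s^n$ in $\det_2(1+sG_0)\E e^{-s\tau}$. This proves the statement about coefficients.

Given $\eta$, the function $e^{-\Lambda_s(\eta)}$ is the Laplace transform of the total length of the loops that meet $\eta$ in a Poisson process of intensity $\mu$. This total length therefore has the same moments as $\tau$. By \eqref{threeG}, $\tau$ has an exponential moment, so the two laws agree.
\end{proof}

We record one more identity. Poisson kernels integrate to $1$, so Kac's formula gives $\iint H\,\E\tau^k/k!=\langle1,G^{k-1}1\rangle_{L^2(m)}$ for $k\ge1$. Equivalently, as power series,
\begin{equation}\label{sumrule}
\iint H(x,y)(1-\E e^{-s\tau})\,dx\,dy=s\int u_s\,dm,\qquad u_s(z):=\E_ze^{-s\tau}.
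\end{equation}
Under $\E_z$ the path is an unconditioned Brownian motion from $z$, run until it exits.

\section{Moments of the determinant}\label{sec-mom}

Lemma~\ref{lem-exist} gives a $q$th moment of $D(s)$ only when $qs$ is small. We improve this by cutting the disk into two pieces of comparable area, which lowers the effective value of $s$.

\begin{prop}\label{balanced}
There is $c_*\in(0,1/2)$ with the following property. Let $m$ be a probability measure on $\DD$ under which two independent points are at hyperbolic distance at least $1/4$ with probability at least $1/4$. Then there is a set of pairs $(x,y)$, of $H$-measure at most $1/c_*$, over which the chords leaving mass at least $c_*$ on each side have $H\otimes\SLE_2$-measure at least $c_*$.
\end{prop}

\begin{proof}
Apply the centerpoint theorem in the Klein model. After a M\"obius map, each closed half-disk has mass at least $1/3$. Partition $\DD$ into $N$ cells of diameter at most $\ep=10^{-3}$. Call a cell heavy if its mass is at least $1/(100N)$. The heavy cells carry mass at least $0.99$.

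Suppose they all lie in a ball of radius $12\ep$. If this ball misses $0$, some closed half-disk has mass at most $0.01$. If it contains $0$, its hyperbolic diameter is less than $1/4$. Both are impossible. So two heavy cells are at distance at least $10\ep$, and a straight chord separates them at positive distance from both. For $(x,y)$ near its endpoints, $\SLE_2$ stays near the chord with positive probability. There are only finitely many pairs of cells, so the constants are uniform.
\end{proof}

\begin{prop}\label{expmom}
For all $q,s>0$, the quantity $M(q,s):=\sup_{0\le s'\le s}\mathbf Ee^{q|\log D(s')|}$ is finite.
\end{prop}

\begin{proof}
This holds for small $qs$ by Lemma~\ref{lem-exist}. By iteration, it suffices to prove $M(q,s)<\infty$ assuming that $M(q',(1-c_*)s)<\infty$ for some $q'>q$. We make a radial cut and then a chordal cut.

\smallskip\noindent\emph{The radial cut.}
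Sample $z,z_1,z_2$ independently from $m$. Then $|z_1-z_2|\ge|z_1-z|$ with probability at least $1/2$. So for $z$ in a set of mass at least $1/3$, the conditional probability is at least $1/4$. Fix such a $z$ and any slit ending at $z$. By Koebe's theorem, the inequality forces $z_1,z_2$ to be at hyperbolic distance at least $\frac12\log2$ in the slit disk. Hence Proposition~\ref{balanced} applies to the slit disk.

The function $u=u_s$ solves $\Delta u=sum$, is bounded away from $0$, and satisfies $1-u\in H_0^1$. Testing against $1/u-1$ gives $\int|\nabla\log u|^2=s\int(1-u)dm\le s$. Therefore
\[
\int\log(1/u)\,dm\le\Bigl(s\iint G\,dm\,dm\Bigr)^{1/2}\le C\sqrt{s\log R}=:b/6 .
\]
So the points $z$ above that also satisfy $u(z)\ge e^{-b}$ have mass at least $1/6$. For these, Lemma~\ref{lem-sle} shows that the radial curve $\eta$ of Proposition~\ref{weld}(iii) has $\Lambda_s(\eta)\le b+1$ with probability at least $e^{-b}/2$.

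\smallskip\noindent\emph{The chordal cut.}
A chord $\eta'$ in the slit disk has $\E\Lambda_s(\eta')\le s/\pi$, by Proposition~\ref{bordered}. By Markov's inequality, a set of measure at least $c_*/2$ of the chords in Proposition~\ref{balanced} has $\Lambda_s(\eta')\le Cs$.

\smallskip\noindent\emph{Conclusion.}
Let $\Pi$ be the measure on $(z,\eta,\eta')$, restricted to these events. Its mass lies between $ce^{-b}$ and $C$. By \eqref{cut}, for $s'\le s$,
\[
e^{q|\log D(s')|}\le C_{q,s}\,e^{(q+1)b}\int e^{q|\log D_1(s')|+q|\log D_2(s')|}\,d\Pi .
\]
Since $b=O(\sqrt{\log R})$, the variable $e^b$ has moments of all orders.

We next bound the law of the pieces under $\mathbf P\otimes\Pi$, using Proposition~\ref{weld} and scaling. Before the restriction, the slit disk has law proportional to $L^2\,d\mathbf P$. So the law of the pieces is dominated by the following measure. Choose $a$ uniformly in $[c_*,1-c_*]$, rescale two independent samples from $\mathbf P$ to areas $a$ and $1-a$, and weight by $C(L_1+L_2)^5$. This weight also has moments of all orders. H\"older's inequality and \eqref{scaling} now bound $M(q,s)$ in terms of $M(q',(1-c_*)s)$.
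\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-mom}]
For $|w|\le1$ and $y\ge0$,
\[
\log|1+wy|-(\Re w)\log(1+y)\le C\bigl(2\log(1+y)-\log(1+2y)\bigr).
\]
Indeed, the bracket is comparable to $\min(y^2,\log(2+y))$, and the left side is at most a constant times this. Sum over $y=s_0/\lambda_j$. The linear terms cancel, and we get
\[
\log|D(s_0w)|\le C'\bigl(|\log D(s_0)|+|\log D(2s_0)|\bigr).
\]
Now apply Proposition~\ref{expmom}.
\end{proof}

\section{Short boundary arcs vs.\ boundary length}\label{sec-arcs}

We prove Lemma~\ref{lem-arcs} in three steps. First we approximate $e_n$ by a function that is insensitive to small changes of $m$. Next we show that the length of a short arc nearly decouples from the rest of the field. Finally we expand their correlation to second order.

Let $h$ be a free-boundary GFF on $\HH$ with mean zero on the unit semicircle. Let
\[
f(z)=-2Q\log\max(1,|z|)+\gamma\operatorname{Cov}(h(z),h(i)),
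\]
which equals $-\gamma\log|1+z^2|$ for $|z|<1$. In this section, under $\E$ the symbols $m,\nu,L$ refer to $h+f$. We normalize $\LF$ as the law of $(t^2m,t\nu)$, where $t$ is sampled from $t^{-2}dt$.

Write $F=A^{-1}e^{-\beta A}e_n$ and $I_r=[-r,r]$. The measure $\LF$ is invariant under hyperbolic rotations about $i$. Rotate a pair of boundary points to $\pm r$, with $r\le1$. If their angular separation is $\vartheta$, then $r=\tan(\vartheta/4)$ and $d\vartheta/\sin^2(\vartheta/2)=(1+r^{-2})dr$. So Proposition~\ref{weld}(i) gives, up to a universal factor that we drop,
\begin{equation}\label{IJ}
\cI(p)=\int_0^1(1+r^{-2})J(p,r)\,dr,\qquad J(p,r)=\LF\bigl[Fg(L)\min(\nu(I_r),L-\nu(I_r))^p\bigr].
\end{equation}

Let $B_\rho$ be the half-disk of radius $\rho$ about $0$. Let $\cF_\rho$ be generated by $h$ outside $B_\rho$, and let $h_\rho$ be the semicircle average. Put
\[
X_\rho=\rho^{3/2}e^{\gamma h_\rho/2},\qquad y_\rho=X_\rho+\nu(I_\rho)+m(B_\rho)^{1/2},\qquad\zeta(p)=\tfrac32p-\tfrac12p^2 .
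\]
Then $\E X_\rho^p=\rho^{\zeta(p)}$. We have $\zeta>1$ on $(1,2)$, with maximum $\zeta(3/2)=9/8$.

Throughout, $r$ is small and $q=\Re p\in[0,3/2)$. The symbols $\lesssim$ and $\wt O$ allow a factor $C_\ep r^{-\ep}$ for every $\ep>0$, locally uniformly in $p$. The symbol $\Xi$ denotes a positive random variable each of whose moments is bounded uniformly in $r$ and $\rho$. For $r/2\le\rho\le1/2$ and $0\le a<2$,
\begin{equation}\label{ymom}
\E[\Xi\,y_\rho^a]\lesssim\rho^{\zeta(a)} .
\end{equation}
To see this, we may take $f=0$. Then $y_\rho/X_\rho$ is independent of $X_\rho$, and its law does not depend on $\rho$. It has all moments below $2$. For the area term this follows from the sum over Whitney squares in Proposition~\ref{reg}, which becomes $\sum_tt^{\zeta(a)-1}$ for $a\in(1,2)$. H\"older's inequality then gives \eqref{ymom}.

\medskip\noindent\emph{Step 1: A Lipschitz approximation.}

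\begin{prop}\label{approx}
For each $r$ there is a function $\Phi$ on finite measures with $|\Phi|\lesssim1$, with Lipschitz constant $\lesssim1$ in total variation, and with $\LF[|F-\Phi(m)|^2;L\in\operatorname{supp}g]\le Cr^{10}$.
\end{prop}

\begin{proof}
We work in $\DD$. The coefficient $e_n$ is a polynomial in $T$ and $\operatorname{tr}G^j$, $2\le j\le n$. Let $N=\log^2(1/r)$. Consider the class of $r^{-M}$-regular measures of mass at most $N$, and replace $T$ by $T_\lambda$ with $\lambda=r^{-M'}$. If $m'\le m$ are in this class, then \eqref{root} gives
\[
|T_\lambda(m)-T_\lambda(m')|\le\|m-m'\|\Bigl(\log\lambda+2\sup_z\int\min(1,\lambda\,\len)\,d\mu_z\Bigr).
\]
Likewise $\operatorname{tr}G^j$ changes by at most $j\|m-m'\|\,\|G\|^{j-2}\sup_z\int G(z,\cdot)^2dm$. The class is closed under minima. So by Proposition~\ref{det}, the modified $e_n$ is bounded and Lipschitz on it, with constants that are powers of $N$. Extend it to all finite measures with the same constants. Multiply by $\min(1/A,N)e^{-\beta A}$ to obtain $\Phi$.

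On $\{L\in\operatorname{supp}g\}$ the measure $\LF$ is finite. The surface rescaled to unit area has density with respect to $\mathbf P$ at most a constant times its boundary length. So the variable $R$ of Lemma~\ref{lem-exist} has a polynomial tail, and $F$ has moments of all orders.

The event $A<1/N$ has measure $O(e^{-cN})$. On $A>N$, both $F$ and $\Phi$ carry the factor $e^{-\beta A}$. The event $NR>r^{-M}$ is negligible for large $M$. Outside these three events, Lemma~\ref{lem-exist} gives $|F-\Phi|\le Cr^5$ once $M'$ is large.
\end{proof}

Define
\[
\Theta(m,L)=\int_0^\infty t^{p-2}\Phi(t^2m)g(tL)\,dt,\qquad\Theta'=\partial_L\Theta .
\]
Let $\Theta_\rho,\Theta'_\rho$ be their values after the area in $B_\rho$ and the length in $I_\rho$ are deleted. In the integral $t\asymp1/L$. So $|\partial_L^j\Theta|\lesssim L^{1-q-j}$, and the Lipschitz constant of $\partial_L^j\Theta$ in $m$ is $\lesssim L^{-1-q-j}$.

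The length remaining after deletion is at least $L_*=\nu(\mathbb R\setminus I_{1/2})$, and $1/L_*$ has moments of all orders. Use Taylor's formula when $y_\rho$ is less than the remaining length, and the size bounds otherwise. For $0\le\rho'\le\rho\le1/2$ and $\max(0,1-q)\le\theta\le1$, this gives
\begin{equation}\label{taylor}
\begin{gathered}
|\Theta_{\rho'}-\Theta_\rho|\lesssim\Xi y_\rho^\theta,\qquad|\Theta'_\rho|\lesssim\Xi,\qquad|\Theta'-\Theta'_\rho|\lesssim\Xi y_\rho^{1/2},\\
|\Theta-\Theta_\rho-\Theta'_\rho\,\nu(I_\rho)|\lesssim\Xi y_\rho^{3/2}.
\end{gathered}
\end{equation}

On the event $\nu(I_r)>L/2$ we have $|\Theta|L^q\lesssim L\le2L_*^{-1/2}\nu(I_r)^{3/2}$. So we may drop the minimum in \eqref{IJ}:
\begin{equation}\label{JTheta}
J(p,r)=\E[\Theta\,\nu(I_r)^p]+\wt O(r^{9/8}).
\end{equation}
For $q>1$, the same estimates with absolute values give the bound $\wt O(r^{\zeta(q)})$. This proves the absolute convergence in Lemma~\ref{lem-arcs}.

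\medskip\noindent\emph{Step 2: Decoupling.}
To cancel the leading term of $J$, put
\[
\Delta_r=\nu(I_r)^p-2^{\zeta(p)}\nu(I_{r/2})^p,\qquad J^\flat(p,r)=J(p,r)-2^{\zeta(p)}J(p,r/2).
\]

\begin{prop}\label{decouple}
For $2r\le\rho\le1/2$ we have $|\E[\Delta_r\mid\cF_\rho]|\le\Xi X_\rho^q(r/\rho)^2$. Consequently, let $r\le\rho\le1/2$ and $|V|\lesssim\Xi y_\rho^\theta$, where $\theta\ge0$ and $q+\theta<2$. If $\rho\le4r$ or $V$ is $\cF_{\rho/2}$-measurable, then
\begin{equation}\label{star}
|\E[V\Delta_r]|\lesssim(r/\rho)^2\rho^{\zeta(q+\theta)} .
\end{equation}
\end{prop}

\begin{proof}
Let $\ep=r/\rho$. By the Markov property,
\begin{equation}\label{markov}
\nu(I_r)=X_\rho\int_{-\ep}^\ep e^{v(w)}\nu^0(dw).
\end{equation}
Here $\nu^0$ is the boundary measure of a GFF on $B_1$ that vanishes on the semicircle, and is independent of $\cF_\rho$. The function $v$ is $\cF_\rho$-measurable and $v(0)=0$. Its $C^2$ norm on $I_{1/2}$ has Gaussian tails, uniformly in $\rho$.

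Let $\bar w$ be the barycenter of $\nu^0$ on $I_\ep$. The $p$th power of the integral is
\[
\nu^0(I_\ep)^p\bigl(1+pv'(0)\bar w+O(\Xi\ep^2)\bigr),
\]
where $\Xi$ depends only on $v$. The middle term has conditional mean zero by reflection symmetry. So $\E[\Delta_r\mid\cF_\rho]=X_\rho^p(d_\ep+O(\Xi\ep^2))$, with $d_\ep$ deterministic and independent of $\rho$ and $f$. For $f=0$ and $\rho=1$, exact scaling gives $\E\Delta_\ep=0$. Hence $d_\ep=O(\ep^2)$.

The bound \eqref{star} now follows from \eqref{ymom}. When $\rho\le4r$ we simply use $|\Delta_r|\le Cy_\rho^q$.
\end{proof}

\begin{prop}\label{first}
For $0<q<3/2$ we have $|J^\flat(p,r)|\lesssim r^{\zeta(1+q/2)}$.
\end{prop}

\begin{proof}
Write $\Theta=(\Theta-\Theta_r)+\sum_\rho(\Theta_{\rho/2}-\Theta_\rho)+\Theta_{\bar\rho}$. The sum is over $\rho=2r,4r,\dots,\bar\rho$, where $\bar\rho\in(1/4,1/2]$. The last term is $\lesssim\Xi(1+L)$, so it contributes $\wt O(r^2)$ to $\E[\Theta\Delta_r]$. To the others apply \eqref{taylor} and \eqref{star} with $\theta=1-q/2$. Since $\zeta<2$, the smallest scale dominates the sum. Conclude with \eqref{JTheta}.
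\end{proof}

\noindent\emph{Step 3: The second term.}
The exponent in Proposition~\ref{first} tends to $1$ as $p\to0$. We now identify the term responsible. Let $r_1=r^{0.9}$ and $r_2=r^{0.97}$, and put $k(p,r)=\E[\nu(I_{r_2})\Delta_r]$. This does not depend on $\beta,n,g$. Splitting $I_{r_2}$ into dyadic shells and using \eqref{star} gives $|k(p,r)|\lesssim r^{\zeta(1+p)}$ for $0\le p\le1/100$.

\begin{prop}\label{second}
There is a continuous function $b$ on $[0,1/100]$ such that
\[
J^\flat(p,r)=b(p)k(p,r)+O(r^{1.01})
\]
uniformly on this interval. Also $b(0)=c\,\LF[FLg'(L)]$ for a universal $c>0$.
\end{prop}

\begin{proof}
By \eqref{taylor},
\[
\Theta=\Theta_{r_1}+\Theta'_{r_1}\nu(I_{r_1}\setminus I_{r_2})+\Theta'_{r_1}\nu(I_{r_2})+\wt O(\Xi y_{r_1}^{3/2}).
\]
We pair each term with $\Delta_r$.
\begin{itemize}
\item Telescoping as above with $\theta=1$, the first term gives $\wt O(r^2/r_1)=\wt O(r^{1.1})$.
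\item Splitting into dyadic shells, the second gives $\wt O(r^2/r_2)=\wt O(r^{1.03})$.
\item By \eqref{ymom}, the last gives $\wt O(r_1^{\zeta(3/2+p)})=\wt O(r^{1.012})$.
\end{itemize}

For the third term, use the representation \eqref{markov} at $\rho=r_1$, and let $\ep=r_2/r_1$. On $I_\ep$ we have $e^v=1+O(\Xi\ep)$. Also $\E\nu^0(I_\ep)^{1+p}\le C\ep$. Hence
\[
\E[\nu(I_{r_2})\Delta_r\mid\cF_{r_1}]=X_{r_1}^{1+p}\bigl(\wt k+O(\Xi\ep^2)\bigr)
\]
with $\wt k$ deterministic. Let $M_\rho=\rho^{-\zeta(1+p)}X_\rho^{1+p}$, a martingale as $\rho$ decreases. Take expectations of the last display with and without the factor $\Theta'_{r_1}$. Since $r_1\ep^2=r^{1.04}$, we obtain
\begin{equation}\label{third}
\E[\Theta'_{r_1}\nu(I_{r_2})\Delta_r]=k(p,r)\,\E[\Theta'_{r_1}M_{r_1}]+\wt O(r^{1.04}).
\end{equation}

Let $\Psi=\int t^{p-1}F(t^2m)g'(tL)\,dt$. This is $\Theta'$ with $F$ in place of $\Phi$, so it does not depend on $r$. Let $\rho\in[r_1/2,r_1]$. Proposition~\ref{approx} and Cauchy--Schwarz give $\E[|\Psi-\Theta'|M_\rho]=O(r^3)$. By \eqref{taylor} and \eqref{ymom},
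\[
\E[|\Theta'-\Theta'_{r_1}|M_\rho]\lesssim r_1^{\zeta(3/2+p)-\zeta(1+p)}\le r_1^{0.12}.
\]
So $\E[\Psi M_\rho]=\E[\Theta'_{r_1}M_{r_1}]+O(r_1^{0.1})$ for all such $\rho$. It follows that $\E[\Psi M_\rho]$ converges to a limit $b(p)$ as $\rho\to0$, at rate $\rho^{0.1}$ and uniformly in $p$. The limit is continuous. With \eqref{third} and \eqref{JTheta}, this proves the expansion.

Finally, take $p=0$ and repeat the last two paragraphs without the factor $\Delta_r$. This gives
\[
\E[\Psi\,\nu(I_{r_2})]=(b(0)+o(1))\,\E\nu(I_{r_2})+O(r^{1.01}).
\]
The left side is $\LF[Fg'(L)\nu(I_{r_2})]$. By rotation invariance, it equals $\LF[FLg'(L)]$ times the harmonic measure of $I_{r_2}$ seen from $i$. Divide by $r_2$ and let $r\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-arcs}]
For $1<q<3/2$, a change of variables in \eqref{IJ} gives
\[
\cI(p)=\int_0^1J\,dr+\frac1{1-2^{\zeta(p)-1}}\Bigl(\int_0^1J^\flat\,\frac{dr}{r^2}-2^{\zeta(p)-1}\int_{1/2}^1J\,\frac{dr}{r^2}\Bigr).
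\]
By Proposition~\ref{first}, the right side is meromorphic for $0<q<3/2$. Since $J(0,r)$ does not depend on $r$, the two terms containing $J$ cancel as $p\downarrow0$.

Set $k=0$ for $r$ above a small universal threshold. For each $r$, both $J^\flat(p,r)$ and $k(p,r)$ tend to $0$ with $p$. By Proposition~\ref{second} and dominated convergence, $\int(J^\flat-bk)r^{-2}dr\to0$. The lemma follows, with $\chi(p)$ a constant multiple of $(1-2^{\zeta(p)-1})^{-1}\int k(p,r)r^{-2}dr$.
\end{proof}

\section{Solving the loop equation}\label{sec-solve}

Fix $\beta>0$. All series in this section are formal power series in $\sigma=s/2\pi$. Let
\[
W(L)=\sum_nW_n(L)\sigma^n,\qquad W_n(L)=\QD_1(L)[e^{-\beta A}e_n].
\]
Let $\mathsf f(\sigma,\xi)=\sum_n\mathsf f_n(\xi)\sigma^n$, where $\mathsf f_n(\xi)=\mathbf E[e_n\mid L^2/4=\xi]$. By \eqref{laws} and \eqref{scaling},
\begin{equation}\label{Wf}
W(L)=\frac L{16}\int_0^\infty A^{\sigma A-3}\,\mathsf f(\sigma A,\xi)\,e^{-\xi-\beta A}\,dA,\qquad\xi=\frac{L^2}{4A}.
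\end{equation}
In particular $W_0(L)=\beta K_2(L\sqrt\beta)/2L$, where $K_j$ is the modified Bessel function.

\begin{prop}\label{small}
Each $W_n$ decays faster than any power of $L$ at infinity. As $L\to0$,
\[
W_0=\frac1{L^3}-\frac\beta{4L}+O(1),\qquad W_1=\frac{2\log L+c'}{4L}+O(1),\qquad W_n=O(1)\quad(n\ge2),
\]
where $c'$ does not depend on $\beta$. The corresponding upper bounds hold with $|e_n|$ in place of $e_n$.
\end{prop}

\begin{proof}
Under $\mathbf P$, the variable $\xi$ has density proportional to $\xi^{-1/2}e^{-\xi}$, and $e_n$ has moments of all orders. In \eqref{Wf} substitute $\frac L{16}A^{-3}dA=L^{-3}\xi\,d\xi$. The coefficient of $\sigma^n$ then involves $A^ne^{-\beta A}\mathsf f_{n-j}(\xi)\log^jA$ for $j\le n$.

The dependence on $A$ is $O(A^{-M})$ for every $M$, which gives the decay. For $n\ge2$ it is also $O(A^{3/2})$, which contributes $O(1)$. For $n=0$ and $n=1$, the expression equals $1-\beta A$ and $A(\log A+\mathsf f_1)$ respectively, up to errors of that type.
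\end{proof}

Let $\wt W$ be the odd extension of $W$ to $\mathbb R$, made into a distribution by taking Hadamard's finite part at $0$. We first exhibit some solutions of the equation that $\wt W$ will turn out to satisfy.

\begin{prop}\label{bessel}
For $u>0$ and $\theta\in\mathbb R$, let $V(L)=\bigl(uK_2(L\sqrt u)-\theta K_0(L\sqrt u)\bigr)/2L$. Then $\wt V*\wt V=-\frac{\pi^2}2\theta\,V(|\cdot|)$ on $\mathbb R\setminus\{0\}$.
\end{prop}

\begin{proof}
Put $\omega=\sqrt{k^2+u}$ and $t=\operatorname{arsinh}(k/\sqrt u)$. The cosine and sine transforms of $K_0(L\sqrt u)$ on $(0,\infty)$ are $\pi/2\omega$ and $t/\omega$. We have $uK_2(L\sqrt u)=(2\partial_L^2-u)K_0(L\sqrt u)$. Division by $L$ corresponds to integration in $k$, and $\partial_k(k\omega)=(2k^2+u)/\omega$. It follows that the Fourier transforms of $\wt V$ and $V(|\cdot|)$ are
\[
-\frac{i\pi}2(k\omega+\theta t)\qquad\text{and}\qquad k\omega t+\frac\theta2t^2+\text{polynomial}.
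\]
The square of the first is $-\frac{\pi^2}2\theta$ times the second, up to a polynomial.
\end{proof}

\begin{prop}[The loop equation]\label{loopeq}
There is a constant $c$ such that $\wt W*\wt W=-c\,\sigma\,W(|\cdot|)$ on $\mathbb R\setminus\{0\}$.
\end{prop}

\begin{proof}
Take $g=\varphi'$ with $\varphi\in C_c^\infty(0,\infty)$. For $1<\Re p<3/2$, integrate each coefficient of \eqref{key} against $e^{-\beta A}g(L)\,d\QD$. The left side gives $\cI(p)$.

By Proposition~\ref{weld}(ii), the first term on the right gives
\[
c_1\iint W(a)W(b)\,\mathsf k_p(a,b)\,da\,db,\qquad\mathsf k_p(a,b)=\int_0^{\min(a,b)}g(|a-b|+2\ell)\,\ell^p\,d\ell .
\]
Proposition~\ref{small} justifies Fubini's theorem. The integral is singular only when one variable, say $a$, tends to $0$. The other then lies in a compact subset of $(0,\infty)$, and
\[
\mathsf k_p(a,b)=\frac{a^{1+p}}{1+p}\,g(b)+\frac{p\,a^{2+p}}{(1+p)(2+p)}\,g'(b)+O(a^{3+\Re p}).
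\]
Only the term $a^{-3}$ of $W(a)$ causes a divergence. So the integral continues meromorphically to $\Re p>0$. As $p\downarrow0$, the middle term leaves $g'(b)/2$, and the rest converges to the finite part at $p=0$. We have $\mathsf k_0=\frac12(\varphi(a+b)-\varphi(|a-b|))$. Counting both singular regions, the limit is
\[
\frac{c_1}2\langle\wt W*\wt W,\varphi\rangle+c_1\int W\varphi'' .
\]

The second term on the right of \eqref{key} is holomorphic for $\Re p>0$ and continuous at $p=0$. This is because $\iint H\,\E\tau^k\le k!A\|G\|^{k-1}$. By \eqref{sumrule}, Lemma~\ref{lem-sle} and Proposition~\ref{weld}(iii), its value at $0$ is
\[
s\,\QD\Bigl[e^{-\beta A}g(L)\,D\int u_s\,dm\Bigr]=c_2s\iint g(L)W(L+2t)\,dt\,dL=\pi c_2\sigma\int W\varphi .
\]

Lemma~\ref{lem-arcs} now gives, coefficient by coefficient,
\[
\chi(p)\Bigl(\int W\varphi''+o(1)\Bigr)\longrightarrow\frac{c_1}2\langle\wt W*\wt W,\varphi\rangle+c_1\int W\varphi''+\pi c_2\sigma\int W\varphi .
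\]
At order $\sigma^0$ the convolution term vanishes, by Proposition~\ref{bessel} with $\theta=0$. Choosing $\varphi$ with $\int W_0\varphi''\ne0$ shows that $\chi(p)\to c_1$. The terms in $\varphi''$ therefore cancel at every order. This proves the equation on $(0,\infty)$, and both sides are even.
\end{proof}

\begin{prop}\label{unique}
There is a real constant $\ka$, independent of $\beta$, such that
\begin{equation}\label{solution}
W(L)=\frac{uK_2(L\sqrt u)-\sigma K_0(L\sqrt u)}{2L},\qquad u-\sigma\log u=\beta-\ka\sigma,
\end{equation}
where $u=\beta+O(\sigma)$.
\end{prop}

\begin{proof}
Write the constant of Proposition~\ref{loopeq} as $c=\pi^2\theta/2$. Let $W^*$ be given by \eqref{solution} with $\theta\sigma K_0$ and $\theta\sigma\log u$ in place of $\sigma K_0$ and $\sigma\log u$. By Proposition~\ref{bessel}, $W^*$ solves the loop equation, and $W_0^*=W_0$. With $\gamma_E$ denoting Euler's constant, the expansions of $K_0$ and $K_2$ at $0$ give
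\[
W^*=\frac1{L^3}+\frac{-\beta+\ka\sigma+\theta\sigma(2\log L-\log4+2\gamma_E)}{4L}+O(1).
\]
Choose $\ka$ so that $W_1-W_1^*=(1-\theta)\log L/2L+O(1)$. For $n\ge2$, the difference $W_n-W_n^*$ is integrable.

Suppose $W$ and $W^*$ agree below order $n\ge1$, and let $V=W_n-W_n^*$. Then $\wt W_0*\wt V$ is supported at $0$. Therefore
\[
P(k)=k\sqrt{k^2+\beta}\int_0^\infty V(L)\sin(kL)\,dL
\]
is an even polynomial. If $n=1$ and $\theta\ne1$, it grows like $k^2\log k$, which is impossible. So $\theta=1$, and $V$ is integrable in every case. By the Riemann--Lebesgue lemma, $P(k)=o(k^2)$. Since $P(0)=0$, we get $P=0$, and hence $V=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-disk}]
It remains to invert the Laplace transform in \eqref{Wf}. Shifting $\beta$ by $-\ka\sigma$ multiplies $\mathsf f$ by $e^{\ka\sigma}$, so we may compute with $\ka=0$.

Fix $L$ and let $\phi(u)=\int_0^\infty t^{-2}e^{-L^2/4t-ut}dt$. The identities $(z^2K_2)'=-z^2K_1$ and $K_0'=-K_1$ show that the $u$-derivative of the expression in \eqref{solution} is $-(1-\sigma/u)\frac L{16}\phi(u)$. Since $\partial_\beta u=(1-\sigma/u)^{-1}$, we get $\partial_\beta W=-\frac L{16}\phi(u)$. Lagrange inversion for $u=\beta+\sigma\log u$ gives
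\[
\partial_\beta^2W=-\frac L{16}\sum_{n\ge0}\frac{\sigma^n}{n!}\,\partial_\beta^n\bigl[\phi'(\beta)\log^n\beta\bigr].
\]

Convolve $t^{-1}e^{-L^2/4t}$ with $t^{a-1}/\Gamma(a)$, and substitute $t=A/(1+v)$. By \eqref{tricomi},
\[
-\phi'(\beta)\,\beta^{-a}=\int_0^\infty A^{a-1}U(a,1,\xi)\,e^{-\xi-\beta A}\,dA .
\]
This holds for $a>0$, and then for all $a$ by analyticity. Multiplication by $\log\beta$ corresponds to $-\partial_a$, and $\partial_\beta$ corresponds to multiplication by $-A$. Hence
\[
\partial_\beta^2W=\frac L{16}\int_0^\infty A^{\sigma A-1}U(\sigma A,1,\xi)\,e^{-\xi-\beta A}\,dA .
\]
Compare this with \eqref{Wf}, and restore $\ka$. By uniqueness of Laplace transforms and induction on the order, $\mathsf f(\sigma,\xi)=e^{\ka\sigma}U(\sigma,1,\xi)$ as power series, for almost every $\xi$. Lemma~\ref{lem-mom} allows us to sum the series inside the conditional expectation for every $\sigma\in\mathbb C$.
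\end{proof}

\section{Brownian loops on the sphere and the central charge}\label{sec-sphere}

We reduce the sphere to the disk by one more cut. The area measure of a quantum sphere is almost surely regular in the spherical metric. Indeed, in the uniform embedding of \cite{AHS2}, the field is a GFF plus a continuous function.

\begin{prop}\label{slit}
Sample $z,w$ independently from the area measure of a unit-area quantum sphere. Let $\eta$ be a whole-plane $\SLE_2$ from $w$ to $z$. Then $T$ exists on the sphere. Each coefficient $e_n$ of the sphere is the conditional expectation, given the sphere, of the coefficient $e_n$ of the slit sphere.
\end{prop}

\begin{proof}
Let $G$ be the Green's function of the sphere with $m$-mean zero. Let $G_\eta$ be the Dirichlet Green's function of the complement of $\eta$. We define diagonal values of all kernels by subtracting $G$ before passing to the diagonal.

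In coordinates with $z=0$ and $w=\infty$, the martingale of Proposition~\ref{bordered} is defined for all $t\in\mathbb R$. As $t\to-\infty$, Koebe's distortion theorem gives $2\pi G_t(a,b)=-t-\log|a-b|+O(e^t)$ and $p_t=1+O(e^t)$, uniformly in the curve. So $G_t(a,b)-p_t(a)q_t(b)$ converges to
\[
G^{z,w}(a,b):=\frac1{2\pi}\log\frac{|b|}{|a-b|}=G(a,b)-G(z,b)-G(a,w)+G(z,w).
\]
Therefore the average of $\det[G_\eta(z_i,z_j)]$ over $\eta$ is $\det[G^{z,w}(z_i,z_j)]$.

The point $z$ enters this matrix through a rank-one term. The determinant is affine in that term, which has $m$-mean zero. After averaging over $z$, the same is true of $w$. So the average over $z,w,\eta$ is $\det[G(z_i,z_j)]$.

We may integrate this identity against $m^{\otimes n}$. Off the diagonal, Koebe's theorem gives $G_\eta\le C(1+|G^{z,w}|)$. On the diagonal, the law of $G_\eta-G^{z,w}$ does not depend on the point, by scale and rotation invariance. It has all moments by Proposition~\ref{bordered}.

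Finally, the difference between $T_\lambda$ on the sphere and on the slit sphere is
\[
-\int G_\eta(a,a)\,m(da)+\frac1\lambda-\int m(da)\int_{\omega\cap\eta\ne\emptyset}e^{-\lambda\,\len}\,d\mu_a .
\]
The last integral is finite, since all the other terms are, and it decreases to $0$. By Proposition~\ref{weld}(iv), $T$ exists on the slit sphere. So it exists on the sphere. In terms of the sphere's $T$, the slit sphere has determinant
\[
e^{sT}\det\nolimits_2(1+sG_\eta)\exp\Bigl(s\int G_\eta(a,a)\,m(da)\Bigr).
\]
By the Hilbert--Carleman formula, its coefficients average to those of $e^{sT}\det_2(1+sG)=D(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sphere}]
By Proposition~\ref{weld}(iv), the slit sphere has law $\mathbf P$ weighted by $L$. Under this law $\xi=L^2/4$ is a standard exponential variable. By Lemma~\ref{lem-mom} we may sum the identities of Proposition~\ref{slit}, and $\E D$ is entire. For $\sigma>0$, Theorem~\ref{thm-disk} and \eqref{tricomi} give
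\[
\E D(2\pi\sigma)=e^{\ka\sigma}\int_0^\infty e^{-\xi}U(\sigma,1,\xi)\,d\xi=\frac{e^{\ka\sigma}}{\Gamma(\sigma)}\int_0^\infty\frac{v^{\sigma-1}\,dv}{(1+v)^{\sigma+1}}=\frac{e^{\ka\sigma}}{\Gamma(1+\sigma)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-charge}]
Put $a=\sigma A$ and $\xi=L^2/4A$. By \eqref{scaling}, the conditional mean of $D(2\pi\sigma)$ is $A^ae^{\ka a}U(a,1,\xi)$ on the disk and $A^ae^{\ka a}/\Gamma(1+a)$ on the sphere. By Stirling's formula, the latter is asymptotic to $e^{\mathsf b_\sigma A}/\sqrt{2\pi\sigma A}$. This proves the claim for the sphere.

For the disk, substitute $v=\sqrt{a/\xi}\,e^y$ in \eqref{tricomi}. Then $\Gamma(a)U(a,1,\xi)$ is the integral over $y\in\mathbb R$ of the exponential of
\[
-\xi v-a\log(1+1/v)=-2\sqrt{a\xi}\cosh y+\tfrac12\xi e^{-2y}+O(a^{-1/2}).
\]
The expansion holds for bounded $y$, and the left side is concave in $y$. Laplace's method gives
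\[
\Gamma(a)U(a,1,\xi)\sim\sqrt\pi\,(a\xi)^{-1/4}e^{\xi/2-2\sqrt{a\xi}},
\]
locally uniformly in $\xi$. Since $2\sqrt{a\xi}=L\sqrt\sigma$, the conditional mean is asymptotic to
\[
\sigma^{1/4}(A/L)^{1/2}\,e^{L^2/8A}\,e^{\mathsf b_\sigma A-\sqrt\sigma L}.
\]
Multiplying by the density $\frac1{16}A^{-3}e^{-L^2/4A}$ finishes the proof.
\end{proof}

\section{Open questions}

Theorem~\ref{thm-charge} identifies the limiting law of area and boundary length. Our equations give no direct access to the conformal embedding of the weighted surface.

\begin{ques}\label{q-field}
Weight the unit-area $\sqrt2$-quantum sphere by $D(s)$, normalize, and embed it using three typical points. Does its area measure converge in law, as $s\to\infty$, to that of the $\sqrt{8/3}$-quantum sphere?
\end{ques}

Our argument is tied to $\gamma=\sqrt2$. At this value the welding curve is the scaling limit of loop-erased random walk, and the welding creates no singularity at the endpoints of a chord. We do not expect closed formulas in general, but the asymptotics should persist.

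\begin{ques}
Prove the analogue of Theorem~\ref{thm-charge} for $\gamma$-LQG weighted by $D(s)^{\mathbf c'/2}$, whenever $\mathbf c+\mathbf c'<1$.
\end{ques}

Finally, the loop equation holds for every value of $\ka$, so it cannot determine this constant.

\begin{ques}
Compute $\ka=2\pi\,\E T-\gamma_E$, where the expectation is over the unit-area sphere.
\end{ques}

\begin{thebibliography}{99}\small
\bibitem{AG} M. Ang and E. Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021).
\bibitem{AHS1} M. Ang, N. Holden and X. Sun. Conformal welding of quantum disks. arXiv:2009.08389.
\bibitem{AHS2} M. Ang, N. Holden and X. Sun. Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{APPS} M. Ang, M. Park, J. Pfeffer and S. Sheffield. Brownian loops and the central charge of a Liouville random surface. \emph{Ann. Probab.} 50 (2022).
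\bibitem{ARS} M. Ang, G. Remy and X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.
\bibitem{AY} M. Ang and P. Yu. Radial conformal welding in Liouville quantum gravity. arXiv:2411.19810.
\bibitem{Ber} N. Berestycki. Diffusion in planar Liouville quantum gravity. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015).
\bibitem{Survey} N. Berestycki. On the spectral geometry of Liouville quantum gravity. arXiv:2512.02538.
\bibitem{BK} N. Berestycki and J. Klein. Spectral expansion of LQG heat trace and KPZ scaling. arXiv:2606.26958.
\bibitem{BW} N. Berestycki and M. D. Wong. Weyl's law in Liouville quantum gravity. arXiv:2307.05407.
\bibitem{BC} M. Bousquet-M\'elou and J. Courtiel. Spanning forests in regular planar maps. \emph{J. Combin. Theory Ser. A} 135 (2015).
\bibitem{Cai} C. Cai. Response calculus for spectral simplicity and joint eigenvalue densities. arXiv:2608.02459.
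\bibitem{CW} D. Chelkak and Y. Wan. On the convergence of massive loop-erased random walks to massive SLE(2) curves. \emph{Electron. J. Probab.} 26 (2021).
\bibitem{Dav} F. David. Conformal field theories coupled to 2-D gravity in the conformal gauge. \emph{Mod. Phys. Lett. A} 3 (1988).
\bibitem{DW} \emph{Determinant weighting of a Liouville quantum disk}. Preprint, arXiv:2612.46873.
\bibitem{DK} J. Distler and H. Kawai. Conformal field theory and 2D quantum gravity. \emph{Nucl. Phys. B} 321 (1989).
\bibitem{DMS} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).
\bibitem{FR} P. Fitzsimmons and J. Rosen. Markovian loop soups: permanental processes and isomorphism theorems. \emph{Electron. J. Probab.} 19 (2014).
\bibitem{GRV} C. Garban, R. Rhodes and V. Vargas. Liouville Brownian motion. \emph{Ann. Probab.} 44 (2016).
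\bibitem{GKLM} A. Gorsky, V. Kazakov, F. Levkovich-Maslyuk and V. Mishnyakov. A flow in the forest. arXiv:2210.07176.
\bibitem{Kos} I. Kostov. Thermal flow in the gravitational $O(n)$ model. arXiv:hep-th/0602075.
\bibitem{LSW} G. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32 (2004).
\bibitem{LW} G. Lawler and W. Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{LeJan} Y. Le Jan. \emph{Markov paths, loops and fields}. Lecture Notes in Math. 2026, Springer, 2011.
\bibitem{MS} N. Makarov and S. Smirnov. Off-critical lattice models and massive SLEs. \emph{XVIth International Congress on Mathematical Physics}, 2010.
\bibitem{PPS} M. Park, J. Pfeffer and S. Sheffield. Brownian loops on non-smooth surfaces and the Polyakov-Alvarez formula. arXiv:2302.02358.
\bibitem{Pol} A. Polyakov. Quantum geometry of bosonic strings. \emph{Phys. Lett. B} 103 (1981).
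\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).
\end{thebibliography}
\end{document}
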